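# Classification with Polynomial Boundaries via Nonparametric Learning of Gaussian Subspaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Decision regions in high dimensions are often described by a few polynomial inequalities. Such a region may involve every coordinate of the predictor, so it cannot be found by projecting onto a few directions. For Gaussian predictors in $\mathbb R^m$, known algorithms for a general Boolean combination of $k$ inequalities of degree $d$ have a running time whose exponent in $m$ grows as the error $\epsilon$ decreases. An exponent free of $\epsilon$ was recently obtained for intersections of quadratic inequalities with noiseless labels. In this article we obtain one for every degree and every Boolean combination. The running time is $F(k,d,\epsilon)\,m^{O(kd)}$, and no statistical query algorithm has an exponent of smaller order. The labels may be arbitrary, in which case the error is within a constant factor of the best in the class, plus $\epsilon$. The factor can be reduced to $1+\mu$ with a larger exponent that is still free of $\epsilon$. The method learns a subspace of nearly Gaussian polynomial features, fits the label nonparametrically on that subspace, and treats the orthogonal residual as noise. The function $F$ comes from a compactness argument and is not explicit.

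**Keywords**: Agnostic learning; Dimension reduction; Polynomial threshold function; Wiener chaos

## 1 Introduction

Many classification rules are built from a small number of polynomial inequalities. Examples include quadratic discriminants, intersections of ellipsoids, and small decision trees with polynomial splits. A rule with $k$ inequalities of degree $d$ on $\mathbb R^m$ has only $O(km^d)$ parameters, so a sample of polynomial size determines it. Computing a good rule from that sample is much harder, even when the predictor is standard Gaussian.

A common way to make such problems tractable is to find a subspace that carries the dependence on the response. In the classifier of Bhattacharya, Page and Dunson [1], the response and a few linear coordinates of the predictor are modeled nonparametrically, while the orthogonal residual is Gaussian and independent of both. The expensive part of the fit then takes place in a dimension unrelated to $m$. This idea does not apply directly to polynomial boundaries. For large $m$, membership in a centered ball of Gaussian measure $1/2$ is nearly independent of any fixed number of linear coordinates.

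There is a substantial literature on learning these rules under the Gaussian distribution. Write OPT for the smallest error in the class. The polynomial regression method of Klivans *et al.* [15], with the bounds of Kane [13] and Pesenti *et al.* [19], attains error $\mathrm{OPT}+\epsilon$ in time $m^{\tilde O(k^2d^2/\epsilon^2)}$. A single inequality with noiseless labels is learned by linear programming. With noisy labels, Diakonikolas *et al.* [7] attain error $O(\mathrm{OPT}^{1-c})+\epsilon$ for a single inequality in polynomial time, for any fixed $c>0$. For linear inequalities a relevant subspace does exist. It is estimated by principal components in Vempala [20] and by iterated conditional moments in Diakonikolas *et al.* [6].

The closest result is that of Diakonikolas, Kane, Ma, Ren and Tran [8]. They ask whether intersections of $k$ quadratic inequalities can be learned in time $m^{O_k(1)}F_k(1/\epsilon)$, and they achieve $m^{O(k)}2^{O_k(\log^3(1/\epsilon))}$ with noiseless labels. To our knowledge the same question has remained open for inequalities of degree three or more, and for general Boolean combinations of quadratic ones.

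We answer it for all $k$ and $d$, and for arbitrary labels. Our procedure attains error
$$K\cdot\mathrm{OPT}+\epsilon\qquad\text{in time}\qquad F(k,d,\epsilon)\,m^{O(kd)},$$
where $K$ depends only on $kd$. For any $\mu>0$ it also attains $(1+\mu)\mathrm{OPT}+\epsilon$, with an exponent that depends only on $kd$ and $\mu$. A guarantee of the latter type was first obtained for halfspaces by Daniely [4].

We use the decomposition of [1], though not its Bayesian machinery, after enlarging the set of coordinates. In high dimensions a polynomial such as $\sum_i(x_i^2-1)/\sqrt{2m}$ behaves like a new Gaussian coordinate. In the limit, every polynomial of bounded degree is a polynomial in such coordinates. We show that a simple iteration identifies a subspace of them, with an independent Gaussian residual whose low order moments carry no information about the label. We then show that, for polynomial boundaries, such a residual can be discarded.

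Several ingredients have earlier sources. Decompositions of polynomials into nearly Gaussian pieces are due to Kane [14] and to De and Servedio [5], and Herry *et al.* [12] give a limiting form. Lemma 3.1 is a version of these results. Step 1 of our algorithm is modeled on [6]. The use of an ultrafilter in place of nested approximations is familiar from combinatorics [10]. Multiplying an indicator by a function that vanishes on its boundary is the device behind Courant's nodal domain theorem.

The article proceeds as follows. Section 2 fixes notation. Section 3 introduces the subspace model and bounds its prediction error, and Section 4 gives conditions that identify the subspace. Section 5 describes the algorithm, Section 6 proves the main theorem, and Section 7 concludes. The lemmas are proved in the appendix.

## 2 Preliminaries

Let $X\sim N_m(0,I_m)$, and let $Y\in\{0,1\}$ have any conditional distribution given $X$. The error of a classifier is $\mathrm{err}(f)=\Pr(f(X)\ne Y)$. We denote by $\mathcal C_r$ the class of functions
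$$f(x)=g\big(1\{p_1(x)>0\},\dots,1\{p_k(x)>0\}\big),\qquad \sum_{i=1}^k\deg p_i\le r,\tag{2.1}$$
where $g:\{0,1\}^k\to\{0,1\}$ is arbitrary. The case of $k$ inequalities of degree $d$ is covered by $r=kd$. Put $\mathrm{OPT}=\inf_{f\in\mathcal C_r}\mathrm{err}(f)$.

We write $\|\cdot\|_q$ for the $L^q$ norm and $\|\cdot\|$ for the $L^2$ norm. Constant polynomials can be absorbed into $g$, so we may assume $k\le r$ and $\|p_i\|=1$. Running time counts arithmetic operations on real numbers.

Let $H_\alpha$ be the orthonormal Hermite polynomials. Let $\mathcal H_j$ be the span of those with $|\alpha|=j$, and let $\Pi_j$ be the orthogonal projection onto $\mathcal H_j$. For $p\in\mathcal H_j$ and $0<i<j$, define
$$M_{p,i}:\mathcal H_i\to\mathcal H_{j-i},\qquad M_{p,i}\,u=\Pi_{j-i}(pu).$$
Represent $p$ by its symmetric coefficient tensor, scaled to have Frobenius norm $\|p\|$. In orthonormal coordinates, $M_{p,i}$ is $\binom ji^{1/2}$ times this tensor arranged as a matrix. Hence
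$$\|M_{p,i}\|_{HS}^2=\tbinom ji\|p\|^2.\tag{2.2}$$

We use four known results for the standard Gaussian distribution. None depends on the dimension.

- **A1** (hypercontractivity, see [16]). If $\deg p\le j$ and $q\ge2$, then $\|p\|_q\le(q-1)^{j/2}\|p\|$.
- **A2** (Carbery and Wright [3]). If $\deg p\le j$ and $\|p\|=1$, then $\Pr(|p|\le\delta)\le Cj\delta^{1/j}$ for an absolute constant $C$.
- **A3** (Gross [11]). For Lipschitz $u$, $E[u^2\log(u^2/Eu^2)]\le2E|\nabla u|^2$.
- **A4** (Nualart and Peccati [17], Peccati and Tudor [18]). Let $p_{a,n}\in\mathcal H_{j_a}$ for $a=1,\dots,l$, where the orders $j_a\ge1$ are fixed and the dimension may vary with $n$. Suppose that the covariance matrix converges and that $\|M_{p_{a,n},i}\|_{op}\to0$ for all $a$ and $0<i<j_a$. Then $(p_{1,n},\dots,p_{l,n})$ converges in law to a centered Gaussian vector with the limiting covariance.

The usual hypothesis in A4 is that the contractions of the coefficient tensors tend to zero. Their norms are constant multiples of $\|M'M\|_{HS}\le\|M\|_{op}\|M\|_{HS}$, so the form above follows.

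## 3 Subspace Model

### 3.1 Gaussian coordinates

Consider a sequence of problems $(X_n,Y_n)$ in dimensions $m_n$, indexed by an infinite set of integers. Fix a free ultrafilter on this set, and let $\lim$ denote limits along it. Such limits exist for bounded sequences of numbers and for tight sequences of laws. Any finite number of them are ordinary limits along one subsequence.

Call a sequence $Z_n$ of functions of $(X_n,Y_n)$ *admissible* if each of its absolute moments is bounded in $n$. The limiting joint laws of finite families of admissible sequences are consistent. By Kolmogorov's extension theorem, one probability space carries a variable $[Z_n]$ for every admissible sequence, with these joint laws. Polynomials and bounded continuous functions commute with $[\,\cdot\,]$ almost surely, and the mean of $[Z_n]$ is $\lim EZ_n$. Put $Y=[Y_n]$.

By A1, every $L^2$-bounded sequence $p_n\in\mathcal H_j$ is admissible. Let $\mathcal P_j$ be the set of their limits. It is closed in $L^2$, being isometric to an ultraproduct of Hilbert spaces. The spaces $\mathcal P_j$ are mutually orthogonal, and $\mathcal P_{\le j}=\mathcal P_0\oplus\dots\oplus\mathcal P_j$ consists of the limits of $L^2$-bounded sequences of polynomials of degree at most $j$. We also write $\Pi_j$ for the projection onto $\mathcal P_j$. Since inner products converge,
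$$\Pi_j[Z_n]=[\Pi_jZ_n].\tag{3.1}$$

For $j\ge1$ define the closed subspace
$$\mathcal G_j=\{\xi\in\mathcal P_j:\ E(\xi uv)=0\text{ for all }u\in\mathcal P_i,\ v\in\mathcal P_{j-i},\ 0<i<j\}.$$
A *coordinate system* $(\xi_a)$ is a union of orthonormal bases of the spaces $\mathcal G_j$. The coordinate $\xi_a$ has *weight* $\omega_a=j$ if it lies in $\mathcal G_j$. A finitely supported multi-index has weight $\mathrm{wt}(\alpha)=\sum_a\omega_a\alpha_a$, and the weighted degree of a polynomial is the largest weight of its monomials. For example, the limit of $\sum_i(x_i^2-1)/\sqrt{2m_n}$ lies in $\mathcal G_2$ when $m_n\to\infty$, whereas the limit of $x_1x_2$ is a product of two coordinates of weight one.

**Lemma 3.1.** *In any coordinate system, the $\xi_a$ are independent standard Gaussians. The variables $H_\alpha(\xi)$ with $\mathrm{wt}(\alpha)=j$ form an orthonormal basis of $\mathcal P_j$.*

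A sequence of classifiers $f_n\in\mathcal C_r$ also has a limit. There are finitely many choices for $k$, $g$ and the degrees $d_1,\dots,d_k$ in (2.1), so these are constant on a set in the ultrafilter. The limits $p_i=[p_{i,n}]$ lie in $\mathcal P_{\le d_i}$, and A2 gives $\Pr(p_i=0)=0$. Define $f$ by (2.1) with these limits. Its discontinuities have probability zero, so
$$\Pr(f\ne Y)=\lim\mathrm{err}(f_n).\tag{3.2}$$

Now split a coordinate system into a countable part $\xi_I$ and a residual $\xi_J$. The model of [1] would require $\xi_J$ to be independent of $(\xi_I,Y)$. We leave the law of $Y$ given $\xi_I$ unrestricted, as there, but require only that
$$E\big(YH_\beta(\xi_J)\mid\xi_I\big)=0\quad\text{whenever }1\le\mathrm{wt}(\beta)\le L.\tag{3.3}$$

### 3.2 Prediction from the subspace

We show that little is lost by ignoring the residual under (3.3). The argument rests on the following finite dimensional property.

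Let $z\sim N_s(0,I_s)$, with coordinates assigned weights in $\{1,\dots,r\}$. Let $f(z)$ have the form (2.1), with weighted degrees summing to at most $r$. Let $w:\mathbb R^s\to[0,1]$ satisfy $E(wH_\beta)=0$ whenever $1\le\mathrm{wt}(\beta)\le L$. We call the pair $(L,K)$ *adequate for $r$* if, in every such situation,
$$\min(Ew,\,1-Ew)\le K\,E|w-f|.\tag{3.4}$$
If $w$ is the conditional probability of the label $1$, then (3.4) says that the better constant classifier is within a factor $K$ of $f$.

**Lemma 3.2.** *For every $r\ge1$ there is a constant $K_r$ such that $(4r,K_r)$ is adequate for $r$.*

**Lemma 3.3.** *For every $r\ge1$ and $\mu>0$ there is an $L$ such that $(L,1+\mu)$ is adequate for $r$.*

**Theorem 3.4.** *Suppose that $(L,K)$ is adequate for $r$ and that (3.3) holds. Put $\pi=E(Y\mid\xi_I)$. Then, for every sequence $f_n\in\mathcal C_r$,*
$$E\min(\pi,1-\pi)\le K\lim\mathrm{err}(f_n).$$

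*Proof.* Let $f$ be the limiting classifier, and fix $\delta>0$. By Lemma 3.1, each $p_i$ is an $L^2$ limit of polynomials in finitely many coordinates with weighted degree at most $d_i$. Since $\Pr(p_i=0)=0$, substituting close enough approximations in (2.1) gives a classifier $\tilde f$ with $\Pr(\tilde f\ne f)\le\delta$.

Let $z$ be the finite vector of residual coordinates that occur in $\tilde f$. Their weights are at most $r$, and $z$ is standard Gaussian and independent of $\xi_I$. Put $w(\xi_I,z)=\Pr(Y=1\mid\xi_I,z)$. By (3.3), for almost every value of $\xi_I$ the functions $w(\xi_I,\cdot)$ and $\tilde f(\xi_I,\cdot)$ meet the requirements of (3.4). Therefore
$$\min(\pi,1-\pi)\le K\,E\big(|w-\tilde f|\mid\xi_I\big)=K\Pr(\tilde f\ne Y\mid\xi_I).$$
Take expectations, apply (3.2), and let $\delta\to0$. ∎

## 4 Identifiability of the Subspace

The algorithm does not observe Gaussian coordinates. It produces polynomials, and conditioning on arbitrary polynomials need not leave a Gaussian residual. We give two closure conditions under which it does.

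Let $\mathcal F$ be a countable family of *features*, each lying in one of $\mathcal P_1,\dots,\mathcal P_L$. Let $\mathcal A$ be the completed $\sigma$-field that they generate. Put $\tau(v)=v/(1+|v|)$, and let $\Psi$ be the set of monomials in the variables $\tau(q)$, $q\in\mathcal F$, including the constant $1$. The span of $\Psi$ is an algebra of bounded variables generating $\mathcal A$, so it is dense in $L^2(\mathcal A)$. The conditions are as follows.

- **B1**: If $p\in\mathcal F\cap\mathcal P_j$, $0<i<j$ and $u\in\mathcal P_i$, then $\Pi_{j-i}(pu)$ lies in the closed span of $\mathcal F\cap\mathcal P_{j-i}$.
- **B2**: If $\psi\in\Psi$ and $1\le j\le L$, then $\Pi_j(Y\psi)\in\mathcal F$.

**Theorem 4.1.** *Under B1 and B2 there is a coordinate system $(\xi_I,\xi_J)$, with $I$ countable, such that $\xi_I$ generates $\mathcal A$ up to null sets and (3.3) holds.*

*Proof.* Let $\mathcal S_j$ be the closed subspace of $\mathcal A$-measurable elements of $\mathcal G_j$. Form $\xi_I$ from orthonormal bases of the $\mathcal S_j$, and $\xi_J$ from orthonormal bases of their orthogonal complements in $\mathcal G_j$. The set $I$ is countable because $L^2(\mathcal A)$ is separable, and $\xi_I$ is $\mathcal A$-measurable by construction.

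We show by induction on $j$ that every feature $p\in\mathcal P_j$ is a function of $\xi_I$. By Lemma 3.1,
$$p=\sum_{\mathrm{wt}(\alpha)=j}c_\alpha H_\alpha(\xi).$$
Suppose that $|\alpha|\ge2$ and that $\alpha$ involves an index in $J$. We can then write $\alpha=\alpha'+e_a$, where $\alpha'$ still involves an index in $J$. Put $i=\omega_a$, so that $0<i<j$ and $H_{\alpha'}\in\mathcal P_{j-i}$. The Hermite recurrence shows that $\xi_aH_{\alpha'}$ equals $\sqrt{\alpha_a}\,H_\alpha$ plus a term of weight less than $j$. Hence
$$\sqrt{\alpha_a}\,c_\alpha=E(p\,\xi_aH_{\alpha'})=E\big(\Pi_{j-i}(p\,\xi_a)\,H_{\alpha'}\big).$$
By B1 and the induction hypothesis, $\Pi_{j-i}(p\,\xi_a)$ is a function of $\xi_I$. It is therefore orthogonal to $H_{\alpha'}$, and $c_\alpha=0$. When $j=1$ there are no such $\alpha$, so no induction hypothesis is needed.

It follows that $p=p'+\zeta$, where $p'$ is a function of $\xi_I$ and $\zeta\in\mathcal G_j$ is orthogonal to $\mathcal S_j$. But $\zeta=p-p'$ is $\mathcal A$-measurable, so $\zeta\in\mathcal S_j$. Thus $\zeta=0$, which completes the induction.

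Finally, let $\beta$ be supported in $J$ with weight $j\in\{1,\dots,L\}$, and let $\psi\in\Psi$. Since $H_\beta\in\mathcal P_j$,
$$E(Y\psi H_\beta)=E\big(\Pi_j(Y\psi)\,H_\beta\big)=0,$$
because B2 makes $\Pi_j(Y\psi)$ a function of $\xi_I$. The span of $\Psi$ is dense in $L^2(\mathcal A)$, so (3.3) follows. ∎

## 5 Computation

We now describe a procedure whose features satisfy B1 and B2 in the limit. Its inputs are $L$, $\epsilon$ and a number of rounds $n$. It builds nested lists $\mathcal F_0,\dots,\mathcal F_n$ of polynomials, beginning with the empty list. Let $\Psi_t$ denote the monomials of degree at most $t$ in $\tau(q)$, $q\in\mathcal F_t$, so that $\Psi_0=\{1\}$. For $t=1,\dots,n$, obtain $\mathcal F_t$ from $\mathcal F_{t-1}$ by Steps 1 and 2.

**Step 1.** For each $\psi\in\Psi_{t-1}$ and $1\le j\le L$, estimate
$$\Pi_j(Y\psi)=\sum_{|\alpha|=j}E\big(Y\psi(X)H_\alpha(X)\big)H_\alpha$$
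by replacing the expectations with averages over a fresh sample. Append the estimate to the list.

**Step 2.** For each $p\in\mathcal F_{t-1}$, with $p\in\mathcal H_j$, and each $0<i<j$, append the leading $t$ left singular vectors of $M_{p,i}$. These are orthonormal elements of $\mathcal H_{j-i}$. Pad with zeros if that space has dimension less than $t$.

After the last round, carry out the nonparametric fit.

**Step 3.** On a fresh sample, minimize the empirical error over the classifiers $1\{s>0\}$ with $s$ in the span of $\Psi_n$.

Call a run *accurate* if every estimate in Step 1 is within $1/n$ of its target in $L^2$. Since $|Y\psi|\le1$, all features in an accurate run have norm at most $2$. By (2.2), the projection $Q$ onto the vectors appended in Step 2 then satisfies
$$\|(I-Q)M_{p,i}\|_{op}\le 2^{L+2}t^{-1/2}.\tag{5.1}$$
Exact singular vectors give the smaller constant $2^{L/2+1}$. We use only (5.1), so numerical approximations suffice.

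The length of $\mathcal F_t$ depends only on $t$ and $L$. The order $j$ of the feature at a given position depends only on that position and on $L$. In a sequence of accurate runs with $n\to\infty$, each position therefore defines a limiting feature.

**Lemma 5.1.** *The limiting features of a sequence of accurate runs with $n\to\infty$ satisfy B1 and B2.*

It remains to bound the cost. With $N$ observations, each estimate in Step 1 has mean squared error at most $\dim(\mathcal H_j)/N\le m^L/N$. By Markov's inequality, a constant multiple of $m^L$ observations makes the run accurate with probability at least $19/20$, where the constant depends only on $n$ and $L$.

The class in Step 3 has VC dimension at most $|\Psi_n|$. Hence $O(|\Psi_n|/\epsilon^2)$ observations put the empirical minimizer within $\epsilon/2$ of the best error in that class, with probability at least $19/20$. Once the features have been evaluated, this minimization is a finite search whose size does not depend on $m$. All other operations involve vectors and matrices of dimension at most $m^L$. The total cost is thus $F'm^L$ observations and $F'm^{O(L)}$ time, for some $F'=F'(n,L,\epsilon)$.

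## 6 Nonparametric Classification

We can now show that the number of rounds needed does not depend on the dimension.

**Theorem 6.1.** *Let $(L,K)$ be adequate for $r$, and let $\epsilon>0$. There is an $n_0=n_0(r,L,K,\epsilon)$ with the following property. For every $n\ge n_0$, every dimension $m$ and every conditional distribution of $Y$, the procedure of Section 5 returns a classifier $\hat f$ such that*
$$\mathrm{err}(\hat f)\le K\cdot\mathrm{OPT}+\epsilon$$
*with probability at least $9/10$.*

*Proof.* By the sampling bounds in Section 5, it is enough to prove a deterministic claim: for all large $n$, every accurate run with $n$ rounds admits an $s$ in the span of $\Psi_n$ with
$$\mathrm{err}(1\{s>0\})\le K\cdot\mathrm{OPT}+\epsilon/2.$$

Suppose that the claim fails for infinitely many $n$. For each of them choose a problem $(X_n,Y_n)$ and an accurate run for which it fails. Choose $f_n\in\mathcal C_r$ with $\mathrm{err}(f_n)\le\mathrm{OPT}_n+1/n$, and pass to the limit as in Section 3. Lemma 5.1 and Theorems 4.1 and 3.4 show that $\pi=E(Y\mid\mathcal A)$ satisfies
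$$E\min(\pi,1-\pi)\le K\lim\mathrm{OPT}_n.$$

The span of $\Psi$ is dense in $L^2(\mathcal A)$ and contains the constants. It therefore contains an $s$ with
$$E|s-(\pi-\tfrac12)|\le\epsilon/8\qquad\text{and}\qquad\Pr(s=0)=0,$$
the second property being arranged by adding a small constant. Wherever $1\{s>0\}$ differs from $1\{\pi>1/2\}$, the excess conditional error is $|2\pi-1|\le2|s-(\pi-\frac12)|$. Hence
$$\Pr(1\{s>0\}\ne Y)\le K\lim\mathrm{OPT}_n+\epsilon/4.\tag{6.1}$$

The variable $s$ is a finite combination of monomials from some fixed round. For large $n$, the same coefficients define a function $s_n$ in the span of $\Psi_n$ in the $n$th run, and $[s_n]=s$. Since $\Pr(s=0)=0$, the left side of (6.1) equals $\lim\mathrm{err}(1\{s_n>0\})$. By the choice of the runs, this limit is at least $K\lim\mathrm{OPT}_n+\epsilon/2$. This contradicts (6.1). ∎

Taking $r=kd$ and $n=n_0$, and applying Lemmas 3.2 and 3.3, gives the results announced in the introduction.

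**Corollary 6.2.** *Let OPT be the infimum of the error over Boolean combinations of $k$ polynomial inequalities of degree at most $d$. Each of the following holds with probability at least $9/10$, for some function $F$ that does not depend on $m$.*

1. *Error at most $K_{kd}\mathrm{OPT}+\epsilon$ is attained with $F(k,d,\epsilon)\,m^{4kd}$ observations, in time $F(k,d,\epsilon)\,m^{O(kd)}$. In particular, the error is at most $\epsilon$ when the labels are noiseless.*
2. *For every $\mu>0$, error at most $(1+\mu)\mathrm{OPT}+\epsilon$ is attained in time $F(k,d,\mu,\epsilon)\,m^{e}$, where $e$ depends only on $kd$ and $\mu$.*

With noiseless labels, $n_0$ need not be known. Run the procedure for $n=1,2,\dots$, and estimate the error of each output to within $\epsilon$ on a fresh sample, with failure probability $2^{-n}/100$. Stop when the estimate is at most $2\epsilon$. With probability at least $0.89$ this happens by $n_0$, and the resulting error is at most $3\epsilon$.

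Neither part of the corollary can be qualitatively improved by statistical query algorithms. The $D=\binom m{kd}$ functions $\mathrm{sign}\prod_{i\in S}x_i$ with $|S|=kd$ are pairwise uncorrelated, and each is the parity of $k$ inequalities of degree $d$. By Blum *et al.* [2], learning them to error $1/4$ requires $\Omega(D^{1/3})$ queries or a tolerance below $D^{-1/3}$. So the exponent must have order $kd$, even without noise. Also, $\mu$ cannot be set to zero: for a single halfspace, error $\mathrm{OPT}+\epsilon$ already requires an exponent that grows polynomially in $1/\epsilon$ [9].

## 7 Conclusions

This article has shown that every region defined by a bounded number of polynomial inequalities of bounded degree can be learned from Gaussian data in time polynomial in the dimension, with an exponent that does not depend on the accuracy. The same procedure tolerates arbitrary label noise. The separation of a nonparametric subspace from a Gaussian residual remains useful here, provided that the subspace is sought among polynomial coordinates.

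The result settles the dependence on the dimension, but not the dependence on the accuracy. The proof gives no numerical bound on $n_0$, and hence none on $F$. With noisy labels, $n_0$ is a constant that must be supplied to the algorithm. For noiseless intersections of quadratic inequalities, the explicit bound of [8] remains preferable. Whether $F$ can be taken polynomial in $1/\epsilon$ is not resolved here.

## Appendix A: Proofs

### A.1 Proof of Lemma 3.1

Let $\xi=[\xi_n]\in\mathcal G_j$ and $0<i<j$. Choose unit vectors $u_n\in\mathcal H_i$ and $v_n\in\mathcal H_{j-i}$ with $E(\xi_nu_nv_n)=\|M_{\xi_n,i}\|_{op}$. The definition of $\mathcal G_j$ shows that these norms have limit zero. Given finitely many coordinates, pass to a subsequence along which the operator norms, the covariance matrix and the joint law converge to their ultrafilter limits. By A4 the coordinates are independent standard Gaussians. In particular, the $H_\alpha(\xi)$ are orthonormal.

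Let $\mathcal Q_j$ be the closed span of the $H_\alpha(\xi)$ of weight at most $j$. It is also the closed span of the ordinary monomials of weight at most $j$. Each such monomial is a limit of polynomials of degree at most $j$, so $\mathcal Q_j\subseteq\mathcal P_{\le j}$.

We prove equality by induction, the case $j=0$ being trivial. By definition, $\mathcal P_j$ is the orthogonal sum of $\mathcal G_j\subseteq\mathcal Q_j$ and the closed span of the variables $\Pi_j(uv)$, with $u\in\mathcal P_i$, $v\in\mathcal P_{j-i}$ and $0<i<j$. By induction, $u\in\mathcal Q_i$ and $v\in\mathcal Q_{j-i}$.

Inequality A1 passes to the limit, so polynomial approximations of $u$ and $v$ in these spaces converge in $L^4$. Hence $uv\in\mathcal Q_j$. Moreover,
$$uv-\Pi_j(uv)\in\mathcal P_{\le j-1}=\mathcal Q_{j-1}.$$
Thus $\Pi_j(uv)\in\mathcal Q_j$, and $\mathcal P_{\le j}=\mathcal Q_j$. Taking the orthogonal complement of $\mathcal Q_{j-1}$ in $\mathcal Q_j$ gives the stated basis of $\mathcal P_j$. ∎

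### A.2 Proof of Lemma 3.2

Put $\bar w=Ew$ and $\eta=E|w-f|\le1$. Replacing $(w,f)$ by $(1-w,1-f)$ if necessary, and discarding the trivial case $\bar w=0$, assume that $0<\bar w\le1/2$. The hypothesis on $w$ states that
$$E(wq)=\bar w\,Eq\quad\text{for every polynomial }q\text{ of weighted degree at most }4r.\tag{A.1}$$

Let $P$ be the product of the nonconstant polynomials defining $f$, scaled so that $\|P\|=1$. Its weighted degree, and hence its ordinary degree, is at most $r$. The function $f$ is locally constant off the null set $\{P=0\}$.

If $\phi$ is smooth and vanishes on $\{P=0\}$, then $f\phi$ is locally Lipschitz, with gradient $f\nabla\phi$ almost everywhere. Indeed, on a segment that avoids $\{P=0\}$ the function $f$ is constant. On any other segment, compare both endpoints with a zero of $P$.

*A bound with a polynomial loss.* We first show that
$$\bar w\le20\delta,\qquad\text{where }\delta=3^r\eta^{1/4}.\tag{A.2}$$
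Write $\Gamma(u)=\sum_a\omega_a(\partial_au)^2$. If $u=\sum_\alpha\hat u_\alpha H_\alpha$ belongs to the Gaussian Sobolev space, then
$$E\Gamma(u)=\sum_\alpha\mathrm{wt}(\alpha)\,\hat u_\alpha^2.$$
In particular $E\Gamma(P)\le r$. By A1 and the triangle inequality, $\|P^2\|\le3^r$ and $\|\Gamma(P)\|\le3^rr$.

Take $u=fP$. Since $|f-w|\le1$, both $\|f-w\|$ and $\|(f-w)^2\|$ are at most $\sqrt\eta$. Then (A.1) and the Cauchy–Schwarz inequality give
$$Eu^2=E(fP^2)\ge\bar w-\delta,\qquad E\Gamma(u)=E\big(f\,\Gamma(P)\big)\le r(\bar w+\delta).$$
They also show that $v=(f-w)P$ satisfies $\|v\|^2\le3^r\sqrt\eta$. Hence $\|v\|^2\le\delta$ and $\|v\|\le\delta$.

Let $\Lambda$ be the projection onto the Hermite terms of weight at most $3r$. By (A.1), $\Lambda(wP)=\bar wP$. Therefore
$$\|\Lambda u\|^2\le(\bar w+\|v\|)^2\le\frac{\bar w}2+2\delta,\qquad\|u-\Lambda u\|^2\le\frac{E\Gamma(u)}{3r}\le\frac{\bar w+\delta}3.$$
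Adding these bounds gives $\bar w-\delta\le5\bar w/6+7\delta/3$, which is (A.2).

*Excluding small $\bar w$.* Put $\kappa=9^{-r}/8$ and $B=192\,r!/\kappa^2$. We next show that
$$\eta\le\kappa\bar w/2\quad\Longrightarrow\quad\bar w\ge e^{-B}/2.\tag{A.3}$$
Define $N=\big(\sum_{j=0}^r|\nabla^jP|^2\big)^{1/2}$, using the Frobenius norms of the derivative tensors. Some derivative of $P$ is a nonzero constant, so $N$ is positive and smooth. Moreover,
$$|\nabla N^2|\le2\sum_{j}|\nabla^jP|\,|\nabla^{j+1}P|\le2N^2,$$
so $|\nabla N|\le N$ and $|\nabla(P/N)|\le2$. The Hermite expansion of $P$ gives
$$EN^2\le\sum_{j=0}^r\frac{r!}{(r-j)!}\le3\,r!.$$

Let $\nu$ be the probability measure with density $w/\bar w$ relative to the Gaussian. By (A.1) and A1,
$$E_\nu P^2=1,\qquad E_\nu P^4\le9^r,\qquad E_\nu N^2\le3\,r!.$$
The Paley–Zygmund inequality gives $\nu(P^2\ge1/2)\ge2\kappa$, and Markov's inequality gives $\nu(N^2>3\,r!/\kappa)\le\kappa$. Under the hypothesis of (A.3), we also have $\nu(f=0)\le\eta/\bar w\le\kappa/2$. Thus $u=fP/N$ satisfies $u^2\ge\kappa/(6\,r!)$ on a set of $\nu$-probability at least $\kappa/2$. Consequently
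$$Eu^2\ge E(wu^2)\ge\frac{\bar w\kappa^2}{12\,r!}.$$

On the other hand, $Ef\le\bar w+\eta\le2\bar w$, so $E|\nabla u|^2\le4Ef\le8\bar w$. Since $u$ vanishes off $\{f=1\}$, Jensen's inequality and A3 give
$$Eu^2\cdot\log\frac1{Ef}\le E\Big(u^2\log\frac{u^2}{Eu^2}\Big)\le16\bar w.$$
Hence $\log(1/Ef)\le B$, and $2\bar w\ge Ef\ge e^{-B}$. This proves (A.3).

*Conclusion.* If $\eta>\kappa\bar w/2$, then $\bar w\le2\eta/\kappa$. Otherwise (A.2) and (A.3) give
$$\bar w=\frac{\bar w^4}{\bar w^3}\le8e^{3B}(20\cdot3^r)^4\,\eta.$$
The larger of these two constants serves as $K_r$. ∎

### A.3 Proof of Lemma 3.3

We first show that for every $\rho>0$ there is an $L_0=L_0(r,\rho)$ with the following property. If a probability measure $\nu$, in any dimension, has the standard Gaussian moments up to ordinary degree $L_0$, then
$$|E_\nu f-Ef|\le\rho\quad\text{for all }f\in\mathcal C_r.\tag{A.4}$$
For a single inequality this is a theorem of Kane [14].

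Suppose that no such $L_0$ exists. Then there are measures $\nu_n$ matching the Gaussian moments up to degree $n$, and classifiers $f_n\in\mathcal C_r$ violating (A.4). Let $p_n$ be the vector of normalized polynomials defining $f_n$, and let $p$ be its limit under the Gaussian distribution, as in Section 3.1.

Fix $\delta>0$. By Lemma 3.1 there are a finite vector of coordinates $\xi=[\xi_n]$ and a polynomial map $h$ with $E|p-h(\xi)|^2\le\delta^2$. For large $n$, any fixed polynomial in $(p_n,\xi_n)$ has the same mean under $\nu_n$ as under the Gaussian. The Gaussian law is determined by its moments, so $\xi_n$ has the same limiting law under both measures. In addition,
$$\lim E_{\nu_n}|p_n-h(\xi_n)|^2\le\delta^2.$$
It follows that $|\lim E_{\nu_n}\phi(p_n)-E\phi(p)|\le2\delta$ for every bounded $1$-Lipschitz function $\phi$. Since $\delta$ is arbitrary, the limiting law of $p_n$ under $\nu_n$ is the law of $p$. That law gives no mass to the coordinate hyperplanes. Hence $\lim E_{\nu_n}f_n=\lim Ef_n$, a contradiction. This proves (A.4).

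Now choose $\rho$ so that $1-2\rho=1/(1+\mu)$, and put $L=rL_0(r,\rho)$. Let $w$ and $f$ be as in the definition of adequacy. As before, assume that $0<\bar w\le1/2$, and let $\nu$ have density $w/\bar w$. All weights are at most $r$, so $\nu$ has the Gaussian moments up to ordinary degree $L_0$. All weights are at least $1$, so $f\in\mathcal C_r$. By (A.4),
$$E|w-f|=\bar w+Ef-2\bar w\,E_\nu f\ \ge\ \bar w+(1-2\bar w)Ef-2\rho\bar w\ \ge\ \frac{\bar w}{1+\mu}.$$
This is (3.4) with $K=1+\mu$. ∎

### A.4 Proof of Lemma 5.1

Let $p=[p_n]$ be a limiting feature of order $j$, and let $u=[u_n]\in\mathcal P_i$ with $0<i<j$. Fix a round $t$ later than the one in which $p_n$ is appended. For $n\ge t$, inequality (5.1) gives
$$M_{p_n,i}\,u_n=\sum_{l=1}^tc_{l,n}v_{l,n}+e_n,\qquad\|e_n\|\le2^{L+2}t^{-1/2}\|u_n\|.$$
Here the $v_{l,n}$ are the features of order $j-i$ appended in Step 2, and the coefficients $c_{l,n}$ are bounded in $n$ by (2.2). Pass to the limit and use (3.1). This shows that $\Pi_{j-i}(pu)$ is within $2^{L+2}t^{-1/2}\|u\|$ of the span of the limiting features of order $j-i$. Letting $t\to\infty$ proves B1.

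Any $\psi\in\Psi$ is the limit of the corresponding monomials $\psi_n\in\Psi_{t-1}$, for some fixed round $t$. In that round, Step 1 appends a feature within $1/n$ of $\Pi_j(Y_n\psi_n)$. By (3.1), the limit of this feature is $\Pi_j(Y\psi)$. This proves B2. ∎
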